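\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}

\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bu}{\mathbf u}
\newcommand{\bj}{\mathbf j}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fk}{\mathfrak k}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\sB}{\mathsf B}
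\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sq}{\mathsf q}
\allowdisplaybreaks

\begin{document}

\title[Weak--strong stability for the Verigin and Mullins--Sekerka problems]
{The Verigin and Mullins--Sekerka problems: weak--strong stability and phase-field convergence rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare a smooth solution of the Verigin problem with phase transition with an arbitrary energy-dissipating weak solution, either of the same problem or of the phase-field model of Kubin and Marveggio. We obtain a stability estimate in every dimension. It allows vacuum and hidden interfaces in the weak solution, and it holds as long as no phase can nucleate. It gives weak--strong uniqueness, and convergence of the phase-field model at the rate $\eps^\alpha$ for every $\alpha<1$. The same method shows that the Cahn--Hilliard equation converges to any smooth Mullins--Sekerka flow for all well-prepared initial data, in every dimension, with an error that is linear in the initial error up to $\eps^\alpha$.

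\medskip
\noindent\textbf{Mathematical Subject Classification (MSC) 2020:} 35R35, 35A02, 35B25, 35B35, 76S05.
\end{abstract}

\maketitle

\section{Introduction}

When two compressible fluids fill a porous medium and can turn into one another, the interface between them moves according to the Verigin problem with phase transition. In the formulation of Kubin, Laux and Marveggio~\cite{KLM}, the unknowns are the density $\rho$ and the indicator function $\chi$ of the denser phase. With $f(\rho)=\rho^m/(m-1)$, they satisfy
\begin{equation}\label{eq:verigin}
\partial_t\rho+\div(\rho\bu)=0,\qquad \bu=-\nabla\mu,\qquad \mu=f'(\rho)-\chi .
\end{equation}
Across the interface $\Gamma$ the chemical potential $\mu$ is continuous, and the pressure $\pi=\rho^m-\lambda\chi$ jumps by $\sigma H$, where $H$ is the mean curvature.

Pr\"uss and Simonett~\cite{PS} developed the theory of classical solutions, and global weak solutions were constructed in~\cite{KLM}. Kubin and Marveggio~\cite{KM} then proposed a phase-field model, in which $\chi$ is replaced by a solution $\varphi$ of
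\begin{equation}\label{eq:AC}
-\eps\Delta\varphi+\tfrac1\eps F'(\varphi)+\lambda=\rho,\qquad F(z)=\tfrac14z^2(z-1)^2 .
\end{equation}
They constructed weak solutions for $d\in\{2,3\}$. Assuming a uniform lower bound on the densities, they proved that a subsequence converges as $\eps\downarrow0$ to a distributional solution of the Verigin problem. No uniqueness is known for such solutions. It has therefore remained open whether the model recovers the classical evolution, even for a short time, and how accurate it is.

Our first main result (cf.~Theorem~\ref{thm:verigin}) answers both questions. Given a smooth solution on $[0,T]$, every weak solution of the phase-field model stays close to it. The error is linear in the initial energy gap and in a weak norm of the initial density error, up to a term $\eps^\alpha$ with $\alpha<1$ arbitrary. We assume neither a lower bound on the density of the weak solution nor a minimizing property. The case $\eps=0$ is a weak--strong uniqueness principle for varifold solutions. Some hypothesis has to exclude nucleation, because the phase has no inertia and may jump. It suffices that the classical phase is the unique minimizer of the energy at its own density. For the solutions of~\cite{KM} this condition is also necessary, up to the borderline case of a tie.

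Our second main result (cf.~Theorem~\ref{thm:MS}) is the same estimate for the Cahn--Hilliard equation and the Mullins--Sekerka problem, where nucleation plays no role. In every dimension, convergence of the initial data and of their energies implies convergence to the smooth flow on its whole interval of existence. The interfacial energies converge as well. Thus the energy convergence hypothesis of Luckhaus and Sturzenhecker~\cite{LS} holds for the Cahn--Hilliard equation up to the first singular time.

Convergence of the Cahn--Hilliard equation to a smooth flow was proved by Alikakos, Bates and Chen~\cite{ABC}, for initial data very close to a matched asymptotic expansion and by means of the spectral estimate of~\cite{Chen94}. Caginalp and Chen~\cite{CC} treated phase-field systems in the same way. For general data, Chen~\cite{Chen96} obtained a varifold solution in the limit, and Le~\cite{Le} obtained the smooth flow for $d\le3$ under additional hypotheses on the limit. Weak solutions of the related Stefan problem go back to Luckhaus~\cite{Luckhaus}. Their quasi-stationary phase-field approximation is due to Sch\"atzle~\cite{Schaetzle}, and the effect of global minimization on them is discussed by R\"oger~\cite{Roeger}.

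The work closest to ours is that of Fischer, Hensel, Laux and Simon~\cite{FHLS}. They prove weak--strong uniqueness in low dimensions for the De Giorgi type Mullins--Sekerka solutions of Hensel and Stinson~\cite{HS}, by reducing to the case in which the weak interface is a graph. Our class of weak solutions differs from theirs, and we need no such reduction. We measure the interfacial error by the excess used in~\cite{JS,FH,FHLS}. Its diffuse form, and the use of test fields that do not see the discrepancy, come from Fischer, Laux and Simon~\cite{FLS}. Lemma~\ref{lem:time} is modelled on the time compactness argument of~\cite{Luckhaus}.

Relative energy arguments usually require all errors to be quadratic. This is the obstacle for conserved flows. The classical potential has a kink along its interface, so the relative dissipation of two solutions whose interfaces are a distance $h$ apart is of order $h$ rather than $h^2$. We accept this linear error. A short computation then gives
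\[
\text{excess}+\int_0^t\text{relative dissipation}\ \lesssim\ \text{initial error}+\int_0^t\|\chi-\bar\chi\|_{L^1},
\]
where $\bar\chi$ is the classical phase. This cannot be closed by Gronwall's lemma. It shows, however, that the difference of the two solutions solves the linearized problem with errors that are bounded in $L^1$ by the same right-hand side. The linearized problem is smoothing. A duality argument in the manner of Holmgren therefore returns the last integral with a small factor on short time intervals.

We say nothing about times after the first singularity of the classical solution. We also assume that the classical interface does not meet $\partial\Omega$, and we do not reach the endpoint $\alpha=1$.

Section~\ref{sec:verigin} treats the Verigin problem. We introduce the error functionals (cf.~Section~\ref{sec:errors}), linearize the equations (cf.~Section~\ref{sec:lin}), prove the relative energy inequality (cf.~Section~\ref{sec:relen}), solve the dual problem (cf.~Section~\ref{sec:dual}) and close the estimate (cf.~Section~\ref{sec:close}). Section~\ref{sec:MS} treats the Cahn--Hilliard equation. Appendix~\ref{app} contains the bounds for the Fourier--Laplace operators that we use.

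\medskip
\paragraph{\bfseries Notation}
The set $\Omega\subset\R^d$, $d\ge2$, is bounded, open, connected and smooth, and $\sigma:=\int_0^1\sqrt{2F}$. We put
\[
\|g\|_*:=\sup\Big\{\int_\Omega g\psi\dd x:\ \|\psi\|_{W^{1,\infty}(\Omega)}\le1\Big\}.
\]
The constants in $\lesssim$, $\simeq$ and $O(\cdot)$, as well as $C$ and $c_0>0$, depend only on $\Omega$, $m$, $\lambda$, $\alpha$ and the classical solution. Any further dependence is shown by a subscript.

For $\eps>0$ and $\varphi\in H^1\cap L^4(\Omega)$ we define the interfacial energy measure, the stress and the phase by
\[
\A:=\tfrac\eps2|\nabla\varphi|^2+\tfrac1\eps F(\varphi),\qquad
\T:=\A\,\mathrm{Id}-\eps\nabla\varphi\otimes\nabla\varphi,\qquad
\chi:=\tfrac1\sigma\int_0^{(\varphi\vee0)\wedge1}\sqrt{2F}.
\]
For $\eps=0$ it is understood that $\varphi=\chi\in BV(\Omega;\{0,1\})$, and that $\chi$ comes with a finite measure $V\ge0$ on $\overline\Omega\times\mathbb S^{d-1}$ satisfying $\int\nu\dd V(\cdot,\nu)=-\sigma\nabla\chi$ in $\Omega$. We then put $\A:=\int\dd V(\cdot,\nu)$ and $\T:=\int(\mathrm{Id}-\nu\otimes\nu)\dd V(\cdot,\nu)$. For $BV$ solutions, $V$ is the varifold of the reduced boundary, with $\A=\sigma|\nabla\chi|$. All time-dependent objects are measurable in time.

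\section{Stability of classical solutions to the Verigin problem}\label{sec:verigin}

Let $m\ge2$ and $\lambda>0$. On $(0,\infty)$ let $r:=(f')^{-1}$ and $p:=r^m$, so that $p'=r$ and $p(z)=zr(z)-f(r(z))$. The sharp-interface energy is
\[
\cE_{\rm sh}(\rho,\chi):=\sigma|\nabla\chi|(\Omega)+\int_\Omega f(\rho)+\chi(\lambda-\rho)\dd x .
\]

\begin{definition}[Classical solution]\label{def:classical}
Let $U(t)\subset\Omega$, $t\in[0,T]$, be open sets whose relative boundaries $\Gamma(t)$ are nonempty compact smooth hypersurfaces in $\Omega$, depending smoothly on $t$. Let $\bar\mu$ be continuous on $\overline\Omega\times[0,T]$ and smooth up to the boundary on each side of the interface. Put $\bar\chi:=\chi_{U}$, and let $H$ be the divergence of the outer normal of $U$. We speak of a classical solution if $\bar\mu>0$, if $\bar\rho:=r(\bar\mu+\bar\chi)$ and $\bar\bu:=-\nabla\bar\mu$ solve the continuity equation in the sense of distributions with no flux through $\partial\Omega$, and if
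\[
\sigma H=\Pi(\bar\mu):=p(\bar\mu+1)-p(\bar\mu)-\lambda\qquad\text{on }\Gamma(t).
\]
\end{definition}

\begin{definition}[Weak solution]\label{def:weak}
Let $\eps\ge0$. A triple $(\rho,\varphi,\bu)$ with $0\le\rho\in L^\infty(0,T;L^m(\Omega))$ and $\rho|\bu|^2\in L^1$ is a weak solution with initial density $\rho_0$ and initial energy $\cE_0$ if the following hold.
\begin{itemize}
\item[i)] For all $\psi\in C_c^\infty(\overline\Omega\times[0,T))$,
\[
\int_\Omega\rho_0\psi(0)\dd x+\int_0^T\!\!\int_\Omega\rho(\partial_t\psi+\bu\cdot\nabla\psi)\dd x\dd t=0 .
\]
\item[ii)] For a.e.\ $t$ and all $Y\in C^1_c(\Omega;\R^d)$, with $\pi:=\rho^m-\lambda\varphi$,
\[
\int_\Omega\nabla Y:\mathrm d\T=\int_\Omega\pi\div Y-\rho\bu\cdot Y\dd x .
\]
\item[iii)] If $\eps>0$, then~\eqref{eq:AC} holds weakly with Neumann boundary condition for a.e.\ $t$. If $\eps=0$, then $\mu:=f'(\rho)-\varphi$ satisfies, for a.e.\ $t$ and all $\mu_*>0$,
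\begin{equation}\label{eq:pot}
\mu\vee\mu_*\in H^1(\Omega),\qquad\nabla(\mu\vee\mu_*)=-\bu\,1_{\{\mu>\mu_*\}} .
\end{equation}
\item[iv)] For a.e.\ $t$, the energy $\cE(t):=\A(\overline\Omega)+\int_\Omega f(\rho)+\varphi(\lambda-\rho)\dd x$ satisfies
\[
\cE(t)+\int_0^t\!\!\int_\Omega\rho|\bu|^2\dd x\dd t'\le\cE_0 .
\]
\end{itemize}
\end{definition}

Integration by parts shows that a classical solution is a weak solution with $\eps=0$, and that its energy $\bar\cE(t):=\cE_{\rm sh}(\bar\rho,\bar\chi)$ satisfies iv) with equality.

\begin{theorem}[Weak--strong stability]\label{thm:verigin}
Let $d\ge2$, $m\ge2$ and $\alpha\in(0,1)$, and let a classical solution on $[0,T]$ be given. There are $\delta_1>0$ and $C$ with the following property. Let $(\rho,\varphi,\bu)$ be a weak solution for some $\eps\ge0$, with
\[
\delta:=(\cE_0-\bar\cE(0))_++\|\rho_0-\bar\rho(0)\|_*+\eps^\alpha\le\delta_1 .
\]
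Assume one of the following conditions.
\begin{itemize}
\item[(a)] For every $t\in[0,T]$, $\bar\chi(t)$ is the unique minimizer of $\cE_{\rm sh}(\bar\rho(t),\cdot)$ in $BV(\Omega;\{0,1\})$.
\item[(b)] $\varphi\in C([0,T];L^1(\Omega))$ and $\|\varphi(0)-\bar\chi(0)\|_{L^1}\le\delta_1$.
\end{itemize}
Then
\begin{align}
\int_0^T\|\varphi-\bar\chi\|_{L^1}+\big|\A(\overline\Omega)-\sigma\Hd(\Gamma)\big|\dd t&\le C\delta,\label{eq:main1}\\
\int_0^T\!\!\int_\Omega|\rho-\bar\rho|^2+\rho|\bu-\bar\bu|^2\dd x\dd t&\le C\delta.\label{eq:main2}
\end{align}
In particular, if $\eps=0$ and the initial data agree, the two solutions coincide.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\in\{2,3\}$, let the classical solution have unit mass, and assume (a). Then the solutions constructed in~\cite{KM} from $\rho_0=\bar\rho(0)$ satisfy~\eqref{eq:main1}--\eqref{eq:main2} with right-hand side $C\eps^\alpha$, for all small $\eps$.
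\end{corollary}

\begin{remark}
For $\eps>0$, Definition~\ref{def:weak} covers the weak solutions of~\cite{KM} whose pressure measure equals $\rho^m$, as is assumed in the sharp-interface theorem there. For $\eps=0$, condition~\eqref{eq:pot} is the weak form of the continuity of $\mu$. It is part of the classical problem, although it is not listed in the definition of distributional solutions in~\cite{KM}. The condition $\bar\mu>0$ holds in the outer phase and on $\Gamma$ whenever the density is positive. In the inner phase it then propagates from the initial data by the minimum principle.
\end{remark}

\begin{remark}
The exponent $\alpha$ cannot exceed $1$, since the transition layer has volume at least of order $\eps$. Condition (a) is also close to necessary. The solutions of~\cite{KM} almost minimize the energy in $\varphi$. If they converge as in~\eqref{eq:main1}--\eqref{eq:main2}, comparison with recovery sequences shows that $\bar\chi(t)$ is a minimizer for a.e.\ $t$, and hence for every $t$. A sufficient condition for (a) is that the outer normal of $U$ has an extension $\xi\in C^1_c(\Omega;\R^d)$, $|\xi|\le1$, for which $\sigma\div\xi+\lambda-\bar\rho$ is negative in $U$ and positive outside. Near $\Gamma$ these signs are automatic for smooth $\xi$ with $\div\xi=H$ on $\Gamma$, because $r(\bar\mu)<p(\bar\mu+1)-p(\bar\mu)<r(\bar\mu+1)$.
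\end{remark}

\subsection{Error functionals}\label{sec:errors}
Fix $\beta\in(0,\frac1{4d})$ with $\frac{1-2\beta}{1+2\beta}\ge\alpha$, and put $\gamma:=\beta/4$. We assume that $\delta\le1$ and that $\eps$ is small. By iv) and Young's inequality, $\A(\overline\Omega)+\int\rho^m\lesssim1$. We choose the representative of $\rho$ that is weakly continuous in time. By approximation, Lipschitz test functions are admissible in i).

Let $s$ be the signed distance to $\Gamma(t)$, negative in $U(t)$. Choose $s_0<1/4$ such that $s$ is smooth in the tube $\{|s|\le3s_0\}\subset\Omega$. Fix smooth diffeomorphisms $\Theta_t$ of $\overline\Omega$ that carry $\Gamma(0)$ to $\Gamma(t)$ and map the normal segments of the tube isometrically to normal segments. They give coordinates $(y,s)$, $y\in\Gamma(0)$, in which $\bar\chi=1_{\{s<0\}}$ and $\mathrm dx=J\dd y\dd s$. Functions on $\Gamma(t)$ are extended constantly along normals. Let $\eta=\eta(s)\in[0,1]$ be a smooth cutoff with $\eta=1$ for $|s|\le s_0$ and $\eta=0$ for $|s|\ge2s_0$. Set
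\[
\xi:=(1-s^2)\eta\nabla s,\qquad\bn:=-\sigma\nabla\chi,\qquad\A^\xi:=\A-\xi\cdot\bn .
\]
The basic differences are
\[
\zeta:=\chi-\bar\chi,\qquad g:=\rho-\bar\rho,\qquad\bj:=\rho(\bu-\bar\bu).
\]
With $\hat\rho:=r(\bar\mu+\chi)$ we put
\begin{gather*}
\mathsf f:=f(\rho)-f(\hat\rho)-f'(\hat\rho)(\rho-\hat\rho),\qquad
\sq:=\mathsf f+|\varphi-\chi|+|\varphi-\chi|^2+\chi(1-\chi).
\end{gather*}
Since $m\ge2$ and $\hat\rho\simeq1$, we have $(\rho-\hat\rho)^2\lesssim\mathsf f$ and $\rho^m\lesssim1+\mathsf f$. The error functionals are the following functions of time:
\begin{gather*}
\sE:=\A^\xi(\overline\Omega)+\int_\Omega\mathsf f,\qquad
\sD:=\int_\Omega\rho|\bu-\bar\bu|^2,\qquad
\sZ:=\int_\Omega|\zeta|,\qquad
\sQ:=\int_\Omega|s||\zeta|,\\
\sN(t):=\|g(0)\|_*+\int_0^t\|\rho\bu-\bar\rho\bar\bu\|_{L^1}\ge\|g(t)\|_*,\qquad
I(t):=\delta+\int_0^t\sZ .
\end{gather*}
We abbreviate
\[
\sB:=\sE+\sN^2+\eps^\alpha,\qquad\sG:=\sB+\sZ,\qquad\sH:=\sG+\sqrt{\sG\sD}.
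\]
Thus $\sB$ collects the quadratic errors, and $\sG$ adds the linear one. The next four lemmas hold at almost every time.

\begin{lemma}[Interfacial excess]\label{lem:excess}
We have $|\bn|\le\A$ and
\begin{gather}
\int s^2\dd\A\lesssim\sE,\qquad\int|s|\dd\A\lesssim\sE+\sZ,\label{eq:mom}\\
\|\varphi-\chi\|_{L^1}\lesssim\eps+\sqrt{\eps\sE},\qquad\int_\Omega|\varphi-\chi|^2+\chi(1-\chi)\lesssim\eps .\label{eq:layer}
\end{gather}
In particular $\int\sq\lesssim\sE+\eps$. In the tube,
\begin{equation}\label{eq:tilt}
\begin{gathered}
\int(\partial_s\chi)_++\int|s||\nabla_y\chi|\lesssim\sE,\qquad
\int|\nabla_y\chi|\lesssim\sqrt\sE,\\
\int|s|^{1/2}|\nabla_y\chi|\lesssim\sqrt{\sE(\sE+\sZ)} .
\end{gathered}
\end{equation}
For $X\in C^1(\Gamma)$ and $Y:=\eta X\nabla s$,
\begin{equation}\label{eq:stress}
\int\nabla Y:\mathrm d(\T-\bar\T)=\sigma\int\eta\nabla X\cdot\mathrm d\nabla\chi+O\big(\|X\|_{C^1}(\sE+\sZ)\big).
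\end{equation}
\end{lemma}

\begin{proof}
For $\eps>0$ let $\ba:=-\sqrt\eps\nabla\varphi$ and $a_0:=\sqrt{2F(\varphi)/\eps}$. Then $\A=\frac12(|\ba|^2+a_0^2)$ and $\T=\A\,\mathrm{Id}-\ba\otimes\ba$. Moreover $\bn=a_0\ba$ on $\{0<\varphi<1\}$, while $\bn=0$ and $\A^\xi=\A$ elsewhere. For $\eps=0$ the formulas for $\A$, $\T$ and $\bn$ hold with $\ba=\nu$ and $a_0=1$, after integration against $V$. Hence $|\bn|\le\A$.

The bound $|\xi|\le1-c_0s^2$ gives the first part of~\eqref{eq:mom}. The second part follows from
\[
\int|s|\dd\A=\int|s|\dd\A^\xi+\sigma\int\zeta\div(|s|\xi)\dd x .
\]
Write $\bn=\nu|\bn|$, so that $\A^\xi\ge(1-\xi\cdot\nu)|\bn|$. Both $(\nu\cdot\nabla s)_-$ and the squared tangential part of $\nu$ are at most $2(1-\xi\cdot\nu)$. Thus~\eqref{eq:tilt} follows from~\eqref{eq:mom} and the Cauchy--Schwarz inequality.

For~\eqref{eq:layer}, we may take $\eps>0$. We have $|\varphi-\chi|^2+\chi(1-\chi)\lesssim F(\varphi)$, which gives the second bound. On $\{0<\varphi<1\}$ we have $\A^\xi\ge\frac12(a_0-\xi\cdot\ba)^2$. Therefore, in all of $\Omega$,
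\[
\sqrt{2F(\varphi)}\le-\eps\,\xi\cdot\nabla\big((\varphi\vee0)\wedge1\big)+\sqrt{2\eps\A^\xi}.
\]
Integrating by parts gives the first bound.

We turn to~\eqref{eq:stress}. Where $|s|\ge s_0$, or where $\eps>0$ and $\varphi\notin(0,1)$, all contributions are $O(\|X\|_{C^1}\sE)$. Elsewhere, $\nabla Y=X\nabla^2s+\nabla s\otimes\nabla X$ annihilates $\nabla s$ and has trace $X\Delta s$. With $\ba':=\ba-a_0\nabla s$ we find
\[
\T:\nabla Y=\bn\cdot(X\Delta s\nabla s-\nabla X)+\tfrac12|\ba'|^2X\Delta s-\ba'\cdot\nabla Y\ba' ,
\]
and $\frac12|\ba'|^2=\A-\nabla s\cdot\bn\lesssim\A^\xi$. For the classical solution the same identity holds with $\ba'=0$ and $\bar\bn\cdot\nabla X=0$. Finally, since $\partial_sX=0$,
\[
\int\eta X\Delta s\nabla s\cdot\mathrm d(\bn-\bar\bn)=\sigma\int\zeta\div(\eta X\Delta s\nabla s)\dd x=O(\|X\|_\infty\sZ).\qedhere
\]
\end{proof}

\subsection{Linearized equations}\label{sec:lin}
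Put
\[
c:=r'(\bar\mu+\bar\chi),\qquad\kappa:=r(\bar\mu+1)-r(\bar\mu).
\]
Both are piecewise smooth and comparable to $1$, and $\kappa$ is Lipschitz. Let $\mu_*:=\frac12\min\bar\mu$ and $\mu^*:=\max\bar\mu+\mu_*$. With $\mu=f'(\rho)-\varphi$ we define
\[
w:=(\mu\vee\mu_*)\wedge\mu^*-\bar\mu .
\]

\begin{lemma}[Bulk equations]\label{lem:bulk}
We have $\|w\|_{H^1}^2\lesssim\sB+\sD$ and $|g-\kappa\zeta|^2\lesssim\sq$. Moreover,
\begin{equation}\label{eq:exp}
g=cw+\kappa\zeta+e_0,\qquad\pi-\bar\pi=\bar\rho w+e_1,\qquad\bj=-\bar\rho\nabla w+e_2,
\end{equation}
where
\[
\|e_0\|_{L^1}+\|e_1\|_{L^1}\lesssim\sG,\qquad\|e_2\|_{L^1}\lesssim\sH,\qquad\int_\Omega|s|^{-\beta}|e_0|\lesssim\sG+\sD .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We check~\eqref{eq:pot} for $\eps>0$ and our choice of $\mu_*$. Since $F'(z)\le z/2$ for $z\le0$, testing~\eqref{eq:AC} with $(\varphi+2\lambda\eps)\wedge0$ gives $\varphi\ge-2\lambda\eps\ge-\mu_*/2$. Testing with truncations of $\varphi^3$ gives $F'(\varphi)\in L^2$, so $\varphi\in H^2$. Hence $\div\T=(\rho-\lambda)\nabla\varphi$, and ii) becomes $\nabla\rho^m=\rho(\nabla\varphi-\bu)\in L^1$.

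The function $z:=f'(\rho)\vee\frac{\mu_*}2$ is a Lipschitz function of $\rho^m$. Its gradient is $\nabla\varphi-\bu$ on $\{f'(\rho)>\mu_*/2\}$ and zero elsewhere. Since $\mu\vee\mu_*=(z-\varphi)\vee\mu_*$, and since $\rho\ge r(\mu_*/2)$ on $\{\mu>\mu_*\}$, we obtain~\eqref{eq:pot}.

\emph{Step 2.} Linear interpolation in $\chi$ gives $\hat\rho-\bar\rho=\kappa\zeta+O(\chi(1-\chi))$. Thus $|g-\kappa\zeta|^2\lesssim\sq$ and $\|g\|_{L^2}^2\lesssim\sG$. Let
\[
\mathcal O:=\{\mu_*<\mu<\mu^*,\ |\varphi-\chi|\le\mu_*/2\},\qquad\mathsf d:=(|\varphi-\chi|\wedge1)+\chi(1-\chi).
\]
Outside $\mathcal O$, either $|\varphi-\chi|>\mu_*/2$, or $|w|\ge\mu_*$ and $|f'(\rho)-f'(\hat\rho)|\ge\mu_*/2$. Hence
\begin{equation}\label{eq:bad}
1+\rho^m\lesssim\sq\quad\text{and}\quad1\lesssim w^2+\mathsf d\qquad\text{outside }\mathcal O .
\end{equation}
In $\mathcal O$ we have $\rho=r(\bar\mu+w+\varphi)\simeq1$ and $w=f'(\rho)-f'(\hat\rho)-(\varphi-\chi)$. So $w^2\lesssim\sq$ everywhere. By~\eqref{eq:pot}, $\nabla w=\bar\bu-\bu$ on $\{\mu_*<\mu<\mu^*\}$, where $\rho\gtrsim1$, and $\nabla w=\bar\bu$ elsewhere. This proves the bound for $\|w\|_{H^1}$.

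In $\mathcal O$, Taylor expansion of $r$ and $p$ gives
\[
|e_0|\lesssim w^2+|\zeta||w|+\mathsf d,\qquad|e_1|\lesssim w^2+|\zeta|+\mathsf d,\qquad e_2=-g\nabla w .
\]
Outside $\mathcal O$ we have $|e_0|\lesssim1+\rho$, $|e_1|\lesssim\sq$ and $|e_2|\lesssim\rho|\bu-\bar\bu|+|\nabla w|$. The unweighted bounds follow from~\eqref{eq:bad} and the Cauchy--Schwarz inequality.

Young's inequality and~\eqref{eq:bad} also give $|s|^{-\beta}|e_0|\lesssim\sq+|\zeta|+|s|^{-2\beta}(w^2+\mathsf d)$. The trace inequality on the level sets of $s$ yields $\int|s|^{-2\beta}w^2\lesssim\|w\|_{H^1}^2$. Since $\mathsf d\le2$, we get from~\eqref{eq:layer} and the choice of $\beta$
\begin{equation}\label{eq:dweight}
\int|s|^{-2\beta}\mathsf d\lesssim\|\mathsf d\|_{L^1}^{1-2\beta}\lesssim(\eps+\sqrt{\eps\sE})^{1-2\beta}\lesssim\sE+\eps^\alpha.\qedhere
\end{equation}
\end{proof}

As a consequence,
\begin{equation}\label{eq:flux}
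\rho\bu-\bar\rho\bar\bu=\bj+g\bar\bu=-\bar\rho\nabla w+cw\bar\bu+e_3,\qquad\|e_3\|_{L^1}\lesssim\sH .
\end{equation}

\begin{lemma}[Young--Laplace law]\label{lem:YL}
For all $X\in C^1(\Gamma)$,
\begin{equation}\label{eq:YL}
\int_\Gamma\kappa wX\dd\Hd=\sigma\int\eta\nabla X\cdot\mathrm d\nabla\chi+O(\|X\|_{C^1}\sH).
\end{equation}
If $X\in C^2(\Gamma)$, the left-hand side is $O(\|X\|_{C^2}\sH)$.
\end{lemma}

\begin{proof}
Subtract the two identities ii) with $Y=\eta X\nabla s$, and insert~\eqref{eq:exp} and~\eqref{eq:flux}. Since $\nabla\bar\rho=-c\bar\bu$ off $\Gamma$,
\[
\int\nabla Y:\mathrm d(\T-\bar\T)=\int_{\Omega\setminus\Gamma}\div(\bar\rho wY)\dd x+O(\|X\|_{C^1}\sH).
\]
The last integral equals $\int_\Gamma\kappa wX$, so~\eqref{eq:stress} gives~\eqref{eq:YL}. For the second claim, replace $\nabla\chi$ by $\nabla\zeta$ and integrate by parts.
\end{proof}

\subsection{Relative energy inequality}\label{sec:relen}
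The signed height of the phase error is
\[
h(y,t):=\int\eta(s)\zeta(y,s,t)\dd s .
\]

\begin{lemma}[Coercivity]\label{lem:coerc}
We have
\begin{equation}\label{eq:height}
\sZ\lesssim\|h\|_{L^1(\Gamma)}+\sQ+\sE+\eps .
\end{equation}
For every $\theta>0$ there are $\delta_0>0$ and $C_\theta$ such that $\sZ\le\delta_0$ implies
\begin{equation}\label{eq:coerc}
\sQ\le\theta\sE+C_\theta(\sN^2+\eps).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} The region $|s|\ge s_0$ is controlled by $\sQ$. For a.e.\ $y$, let $h_+:=\int_0^{s_0}\chi\dd s$ and $h_-:=\int_{-s_0}^0(1-\chi)\dd s$, and let $v$ be the positive variation of $\chi(y,\cdot)$ on $(-s_0,s_0)$. If $v\ge1/3$, then $h_+\wedge h_-\le3s_0v$. Otherwise $\chi\le2/3$ a.e.\ on $(0,s_0)$ or $\chi\ge1/3$ a.e.\ on $(-s_0,0)$, and then $h_+\wedge h_-\le3\int\chi(1-\chi)\dd s$. Since $h_++h_-=|h_+-h_-|+2(h_+\wedge h_-)$, integration in $y$ and Lemma~\ref{lem:excess} give~\eqref{eq:height}.

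\emph{Step 2.} On a compact smooth manifold with boundary, Poincar\'e's inequality on small cells gives
\[
\int v^2\le l\int|\nabla v|+C_l\Big(\int v\Big)^2\qquad\text{for }0\le v\le1,\ l>0 .
\]
We apply this to $|\zeta|$ on $\{|s|\ge s_0\}$, and on each level set of $s$ with $0<|s|<s_0$, where we multiply by $|s|$ and integrate. Let $M(s):=\int|\zeta(y,s)|\dd y$. For $s'$ between $0$ and $s$, the bound on $(\partial_s\chi)_+$ gives $M(s)\le M(s')+C\sE$. Hence $|s|M(s)\lesssim\sZ+\sE$. Using $|\zeta|=\zeta^2+\chi(1-\chi)$ and Lemma~\ref{lem:excess}, we obtain
\begin{equation}\label{eq:Q}
\sQ\le Cl\sE+C_l\sZ(\sZ+\sE)+C\eps .
\end{equation}

\emph{Step 3.} Let $\|\phi\|_{C^1(\Gamma)}\le1$ and $l'\in(0,1)$. In $\int_\Gamma h\phi$, replace $\eta(s)$ by $\eta(s/l')$, and then $\zeta$ by $g/\kappa$. Since $|g-\kappa\zeta|^2\lesssim\sq$, this gives
\[
\Big|\int_\Gamma h\phi\Big|\lesssim\frac{\sQ+\sN}{l'}+\sqrt{l'(\sE+\eps)} .
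\]
Also $|\nabla h|(\Gamma)\lesssim\sqrt\sE$ by~\eqref{eq:tilt}. Ehrling's lemma for $BV\subset L^1\subset(C^1)'$ and~\eqref{eq:height} therefore give, for every $\theta'>0$,
\[
\sZ\le\sqrt{\theta'(\sE+\eps)}+C_{\theta'}(\sN+\sQ+\sE+\eps).
\]
Multiplying by $\sZ\le\delta_0$ and using Young's inequality, we get
\[
\sZ^2\le2\theta'(\sE+\eps)+C_{\theta'}\sN^2+C_{\theta'}\delta_0(\sQ+\sE+\eps).
\]
Insert this into~\eqref{eq:Q}, and choose $l$, $\theta'$ and $\delta_0$ small, in this order.
\end{proof}

\begin{proposition}\label{prop:relen}
There is $\delta_0>0$ with the following property. If $T'\le T$ and
\begin{equation}\label{eq:close}
\sZ\le\delta_0\qquad\text{a.e.\ in }(0,T'),
\end{equation}
then $\sQ\lesssim\sB$ a.e.\ in $(0,T')$, and
\begin{equation}\label{eq:relen}
\esssup_{(0,t)}\sB+\int_0^t\sD\lesssim I(t)\qquad\text{for all }t\le T' .
\end{equation}
\end{proposition}

\begin{proof}
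Let $\mathcal R:=\cE-\bar\cE-\int\bar\mu g$. We have the identities
\[
f(\rho)-\rho(\bar\mu+\chi)=\mathsf f-p(\bar\mu+\chi),\qquad
\A(\overline\Omega)-\sigma\Hd(\Gamma)=\A^\xi(\overline\Omega)+\sigma\int\zeta\div\xi .
\]
Together with linear interpolation of $p(\bar\mu+\chi)$ in $\chi$, they give
\[
\mathcal R=\sE+\int\zeta\big(\sigma\div\xi-\Pi(\bar\mu)\big)+\int(\varphi-\chi)(\lambda-\rho)+O(\eps).
\]
The weight in the first integral is Lipschitz and vanishes on $\Gamma$. The second integral is $O(\eps+\sqrt{\eps\sE})$ by~\eqref{eq:layer}. Choosing $\theta$ small in~\eqref{eq:coerc}, we obtain
\begin{equation}\label{eq:lower}
\tfrac12\sE\le\mathcal R+C(\sN^2+\eps).
\end{equation}

Next we use the energy inequality, the classical energy identity, and the two continuity equations tested with $\bar\mu$. They yield
\[
\mathcal R(t)+\int_0^t\sD\le C\delta-\int_0^t\!\!\int_\Omega\bj\cdot\bar\bu+g\,\partial_t\bar\mu .
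\]
Off $\Gamma$ we have $c\,\partial_t\bar\mu=\div(\bar\rho\nabla\bar\mu)$. By~\eqref{eq:exp} and an integration by parts,
\[
-\int_\Omega\bj\cdot\bar\bu+g\,\partial_t\bar\mu=\int_\Gamma w\,[\![\bar\rho\,\partial_s\bar\mu]\!]\dd\Hd+O(\sH),
\]
where $[\![\cdot]\!]$ is the outer trace minus the inner trace. The jump is smooth, so the right-hand side is $O(\sH)$ by Lemma~\ref{lem:YL}. Thus
\[
\mathcal R(t)+\tfrac12\int_0^t\sD\lesssim\delta+\int_0^t\sG .
\]
Finally, $\sN'\lesssim\sqrt\sD+\sqrt\sG$, so $(\sN^2)'\le\theta\sD+C_\theta\sG$ for every $\theta>0$. Combining these bounds with~\eqref{eq:lower} gives
\[
\sB(t)+\int_0^t\sD\lesssim I(t)+\int_0^t\sB ,
\]
and Gronwall's lemma concludes the proof.
\end{proof}

From now on we assume~\eqref{eq:close}. In particular, $\int_0^t(\sG+\sD)\lesssim I(t)$ for $t\le T'$.

\subsection{The dual problem}\label{sec:dual}
Fix a finite atlas of $\Gamma(0)$, with cutoffs $\vartheta(y)$ compactly supported in the charts, such that the interiors of the sets $\{\vartheta=1\}$ cover $\Gamma(0)$. We work in one chart. Let $0\le t_0<t_1\le T'$ with $t_1-t_0\le\tau\le1$. Let $\phi(y,t)$ be smooth and compactly supported in $\{\vartheta=1\}\times(t_0,t_1)$, with $|\phi|\le1$. Our aim is to bound $\iint h\phi$ independently of $\phi$.

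Let $\kappa_0$, $J_0$ and the inverse metric $\mathsf g^{ij}$ be taken at $s=0$, and let the subscripts $\pm$ denote traces from $\pm s>0$. All of these are smooth functions of $(y,t)$. For $k\in\R^{d-1}$ and $\operatorname{Re}\Lambda\ge1$, put
\begin{gather*}
P:=1+\mathsf g^{ij}k_ik_j,\qquad\omega_\pm:=\Big(P+\frac{c_\pm}{\bar\rho_\pm}\Lambda\Big)^{1/2},\\
\Sigma:=\bar\rho_+\omega_++\bar\rho_-\omega_-,\qquad L:=\kappa_0^2\Lambda+\sigma P\Sigma .
\end{gather*}
We write $\omega$ for $\omega_\pm$ on the side $\pm s>0$. The operators $\Op$ and the symbol classes $\cS(M)$ are defined in Appendix~\ref{app}. We use the weights
\[
a:=\kk+|\Lambda|^{1/2},\qquad b:=a+\kk^2 .
\]
We have $|\arg\omega|\le\pi/4$ and $\operatorname{Re}\omega\simeq a$. The numbers $\Lambda$ and $\Sigma$ lie in the same closed quadrant, so $|L|\simeq|\Lambda|+\kk^2a\simeq ab$. The chain rule now gives, uniformly in $s$,
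\begin{equation}\label{eq:symbols}
\begin{gathered}
\omega,\Sigma\in\cS(a),\qquad L^{-1}\in\cS((ab)^{-1}),\\
e^{-\omega|s|}\in\cS(e^{-c_0a|s|}),\qquad1-e^{-\omega|s|}\in\cS(1\wedge a|s|).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:dual}
Let $\fk:=e^{-\omega|s|}+\sigma P\Sigma L^{-1}(1-e^{-\omega|s|})$. Then
\[
\Big|\int_0^{t_1}\!\!\iint\zeta\,\vartheta\eta J_0\Op(\fk)\phi\dd y\dd s\dd t\Big|\lesssim\tau^\gamma I(t_1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1 (Approximate solution).} Define
\begin{equation}\label{eq:psi0}
\psi^0:=\vartheta\eta\Op\big(\kappa_0e^{-\omega|s|}L^{-1}\big)\phi,\qquad X:=-\vartheta\Op(\Sigma L^{-1})\phi .
\end{equation}
The function $\psi^0$ is continuous and smooth on each side of $\Gamma$. It vanishes near $t=t_1$, and $[\![\bar\rho\,\partial_s\psi^0]\!]=\kappa_0X$. The symbols of $\psi^0$ and $\nabla\psi^0$ lie in $\cS(b^{-1})$. Those of $X$ and $\nabla X$ lie in $\cS(b^{-1/2})$. The symbol of $\partial_t\psi^0$ lies in $\cS(e^{-c_0a|s|})\subset\cS(|s|^{-\beta}a^{-\beta})$. By~\eqref{eq:gain},
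\begin{equation}\label{eq:psibounds}
|\psi^0|+|\nabla\psi^0|+|s|^\beta|\partial_t\psi^0|+\|X\|_{C^1}\lesssim\tau^\gamma .
\end{equation}
Time derivatives at fixed $x$ and at fixed $(y,s)$ differ by $O(|\nabla\psi^0|)$, so this holds for both.

\emph{Step 2 (Correction).} Off $\Gamma$, let $\mathcal L:=c(\partial_t+\bar\bu\cdot\nabla)+\div(\bar\rho\nabla\,\cdot\,)$ and $R:=\mathcal L\psi^0$. In the coordinates,
\[
\mathcal L=c_\pm\partial_t+\bar\rho_\pm(\partial_s^2+\mathsf g^{ij}\partial_i\partial_j-1)+s\mathcal L_2+\mathcal L_1 .
\]
Here $\mathcal L_2$ is a combination of $\partial_t$ and second spatial derivatives, and $\mathcal L_1$ is a spatial operator of first order, both with piecewise smooth coefficients. The leading symbol cancels, because $-c_\pm\Lambda+\bar\rho_\pm(\omega_\pm^2-P)=0$. A factor $s$ gains $a^{-1}$, at the cost of decreasing $c_0$. So does each derivative that falls on a cutoff or on the $(y,t)$-dependence of the symbol. Hence the symbols of $R$, $\nabla R$ and $\partial_tR$ lie in the classes with weights
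\[
b^{-1}e^{-c_0a|s|},\qquad e^{-c_0a|s|},\qquad ae^{-c_0a|s|},
\]
respectively. By~\eqref{eq:gain},
\[
|R|+|s|^\beta|\nabla R|+|s|^{1+\beta}|\partial_tR|\lesssim\tau^\gamma .
\]
To compare two points on the same side at parabolic distance $l$, move both a distance $l$ away from $\Gamma$ along the normal. This shows that $R$ has norm $O(\tau^\gamma)$ in the parabolic H\"older space of order $1-\beta$ on each side.

Let $\psi^1$ solve the backward transmission problem
\[
\mathcal L\psi^1=-R,\qquad[\![\psi^1]\!]=[\![\bar\rho\,\partial_s\psi^1]\!]=0,\qquad\partial_\nu\psi^1|_{\partial\Omega}=0,\qquad\psi^1(t_1)=0 .
\]
We use the classical Schauder estimate: if the source is H\"older continuous of order $1-\beta$ on each side and vanishes near $t_1$, then the solution exists and is bounded by the source in the parabolic H\"older space of order $3-\beta$ on each side. After pulling back by $\Theta_t$ and reflecting across $\Gamma(0)$, this is Solonnikov's theorem for parabolic systems with complementing boundary conditions~\cite{Sol}, \cite[Chapter VII]{LSU}. Hence
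\[
|\psi^1|+|\nabla\psi^1|+|\partial_t\psi^1|\lesssim\tau^\gamma .
\]

\emph{Step 3 (Testing).} Test the difference of the continuity equations with the Lipschitz function $\psi:=\psi^0+\psi^1$, and insert~\eqref{eq:exp} and~\eqref{eq:flux}. Since $\mathcal L\psi=0$, the terms containing $w$ add up to
\[
\int_\Omega cw(\partial_t\psi+\bar\bu\cdot\nabla\psi)-\bar\rho\nabla w\cdot\nabla\psi\dd x=\int_\Gamma\kappa wX\dd\Hd .
\]
The initial term is $O(\tau^\gamma\delta)$. The terms containing $e_0$ and $e_3$ are $O(\tau^\gamma(\sG+\sD))$ at each time. With Lemma~\ref{lem:YL} we get
\begin{equation}\label{eq:tested}
\int_0^{t_1}\Big(\int\kappa\zeta\,\partial_t\psi\dd x+\sigma\int\eta\nabla X\cdot\mathrm d\nabla\chi\Big)\dd t=O(\tau^\gamma I(t_1)).
\end{equation}
By~\eqref{eq:psibounds} and the bounds on $\psi^1$, the first inner integral equals
\[
-\iint\zeta\,\vartheta\eta J_0\Op\big(\kappa_0^2\Lambda e^{-\omega|s|}L^{-1}\big)\phi\dd y\dd s+O(\tau^\gamma\sZ).
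\]
In the second, freezing the metric and the Jacobian at $s=0$ costs $C\tau^\gamma\int|s||\nabla_y\chi|\lesssim\tau^\gamma\sE$. We then use $\nabla_y\chi=\nabla_y\zeta$ and integrate by parts in $y$. Terms of first order in $X$ have symbols in $\cS(b^{-1/2})$, so the result is
\[
-\iint\zeta\,\vartheta\eta J_0\Op(\sigma P\Sigma L^{-1})\phi\dd y\dd s+O(\tau^\gamma\sG).
\]
The two symbols add up to $\fk$.
\end{proof}

\subsection{Control of the phase error}\label{sec:close}
At $s=0$ we have $\fk=1$. To replace $\Op(\fk)\phi$ by $\phi$ for $s\ne0$, we need some regularity of $\zeta$ in $y$ and in $t$. The former is~\eqref{eq:tilt}, and the latter is the next lemma. Let $\eta_S(s)\ge0$, $S\in2^{\mathbb Z}$, be a smooth dyadic partition of unity, with $\eta_S$ supported in $\{S/2\le|s|\le2S\}$. Put $A_S:=\{S/4\le|s|\le4S\}$.

\begin{lemma}[Time translations]\label{lem:time}
For small $S$ and $0<u\le S^{3/2}$, with $\zeta$ extended by zero to $t<0$,
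\[
\int_0^{t_1}\!\!\iint\eta_S|\zeta(t)-\zeta(t-u)|\dd y\dd s\dd t\lesssim S^{1/4}I(t_1)+\int_0^{t_1}\!\!\int_{A_S}\sq\dd x\dd t .
\]
\end{lemma}

\begin{proof}
The times $t<u$ contribute at most $CuS^{-1}\esssup_{(0,t_1)}\sQ\lesssim S^{1/2}I(t_1)$. Let $t>u$. We mark values at time $t-u$ by a prime and work in one chart. The function $\tilde g:=Jg$ solves $\partial_t\tilde g+\div\tilde\bj=0$ in the coordinates, with $|\tilde\bj|\lesssim|\bj|+|g|$. Also $\tilde g=J\kappa\zeta+O(\sqrt\sq)$, and
\[
|\chi-\chi'|\le|\chi-\chi'|^2+\chi(1-\chi)+\chi'(1-\chi').
\]
With $\Phi:=\vartheta\eta_S(\zeta-\zeta')$, Young's inequality therefore gives
\[
c_0\iint|\Phi|\le\iint\Phi(\tilde g-\tilde g')+C\iint_{A_S}(\sq+\sq')+Cu\sZ' .
\]
Let $\Phi_l$ be the mollification of $\Phi$ in $(y,s)$ at scale $l:=S^{5/4}$. By~\eqref{eq:mom}, the total variation of $\Phi$ is $O((\sG+\sG')/S)$. Since $|\Phi|\le1$ and $|\tilde g|\lesssim1+\sq$,
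\[
\Big|\iint(\Phi-\Phi_l)(\tilde g-\tilde g')\Big|\lesssim\frac lS(\sG+\sG')+\iint_{A_S}(\sq+\sq').
\]
Next, $|\nabla\Phi_l|\lesssim\Phi^\sharp/l$, where $\Phi^\sharp\le1$ is the average of $|\Phi|$ over balls of radius $l$. Moreover,
\[
|\tilde\bj|\Phi^\sharp\lesssim\rho|\bu-\bar\bu|^2+g^2+\sq+\Phi^\sharp .
\]
The continuity equation thus gives
\[
\Big|\iint\Phi_l(\tilde g-\tilde g')\Big|\lesssim\frac1l\int_{t-u}^t(\sG+\sD)+\frac ul(\sZ+\sZ').
\]
Integrate in $t$, and note that $l/S$ and $u/l$ are at most $S^{1/4}$.
\end{proof}

\begin{proposition}\label{prop:closed}
Under~\eqref{eq:close} we have $I(T')\lesssim\delta$.
\end{proposition}

\begin{proof}
\emph{Step 1 (Tangential errors).} Call a function $W(y,s,t)$ \emph{tangential} if
\[
W=\partial_jW^j+W^0,\qquad|W^j|+|W^0|\lesssim|s|^{1/2},
\]
where $W^j$ and $W^0$ are supported in $\operatorname{supp}(\vartheta\eta)$. By~\eqref{eq:tilt} and $\sQ\lesssim\sB$, such a function satisfies
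\begin{equation}\label{eq:tang}
\Big|\iint\zeta W\Big|\lesssim\iint|s|^{1/2}(|\nabla_y\chi|+|\zeta|)\lesssim\sqrt{\sB\sG}.
\end{equation}
If $\fm\in\cS(\kk^2b^{-1}(1\wedge a|s|))$, then $\vartheta\eta J_0\Op(\fm)\phi$ is tangential. This follows from~\eqref{eq:extract}, \eqref{eq:block} and
\[
\sum_{i,j\ge0}\frac{2^i}{2^j+4^i}\big(1\wedge(2^i+2^j)|s|\big)
\lesssim\sum_{j\ge0}\big(2^{-j/2}+j2^{-j}\big)(1\wedge2^j|s|)\lesssim|s|^{1/2},
\]
where we separated the cases $i\le j$ and $i>j$. By~\eqref{eq:symbols}, this applies to $\fm=\fk-e^{-\omega|s|}$.

\emph{Step 2 (The caloric extension).} It remains to treat
\[
W:=\vartheta\eta J_0\Op(1-e^{-\omega|s|})\phi .
\]
The subordination formula
\[
e^{-\omega|s|}=\int_0^\infty\frac{|s|e^{-s^2/4u}}{\sqrt{4\pi u^3}}\,e^{-u\omega^2}\dd u
\]
shows that $\Op(e^{-\omega|s|})\phi$ is an average of values of $\phi$, with total weight at most $1$. Hence $|W|\lesssim1$. Multiply the symbol $1-e^{-\omega|s|}$ by $1=(P+c_\pm\Lambda/\bar\rho_\pm)\omega^{-2}$. Since $b\lesssim a^2$, the part containing $P$ is tangential by Step 1. In the other part, $\Lambda$ is a time derivative. We obtain
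\[
W=W^{\rm tan}+\partial_tW^{\rm time},
\]
where $W^{\rm tan}$ is tangential and $W^{\rm time}$ has a symbol in $\cS(|s|/a)$. All these functions vanish near $t_1$, and we extend them by zero to later times. By~\eqref{eq:incr},
\[
|W^{\rm time}(t+u)-W^{\rm time}(t)|\lesssim|s|u^{2/5}.
\]

Fix a small $S_0$. The layers $S>S_0$ contribute at most $C\sQ/S_0$ to $\iint\zeta W$. For $S\le S_0$, let $W_S(t)$ be the mean of $W$ over $(t,t+S^{3/2})$. Moving the translation onto $\zeta$ and applying Lemma~\ref{lem:time}, we find
\[
\sum_{S\le S_0}\Big|\int_0^{t_1}\!\!\iint\eta_S\zeta(W-W_S)\Big|\lesssim S_0^{1/4}I(t_1)+\int_0^{t_1}\sB .
\]
The time mean of $W^{\rm tan}$ is again tangential. On the support of $\eta_S$, the time mean of $\partial_tW^{\rm time}$ is $O(S\cdot S^{-9/10})$. Therefore
\[
\sum_{S\le S_0}\Big|\iint\eta_S\zeta W_S\Big|\lesssim\sqrt{\sB\sG}+S_0^{1/10}\sZ .
\]

\emph{Step 3 (Iteration).} Proposition~\ref{prop:dual} and Steps 1 and 2 give
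\[
\Big|\int_{t_0}^{t_1}\!\!\int_\Gamma h\phi\dd\Hd\dd t\Big|\le C(\tau^\gamma+S_0^{1/10})I(t_1)+C_{S_0}\int_0^{t_1}\sqrt{\sB\sG}.
\]
Take the supremum over $\phi$, sum over the charts, and use~\eqref{eq:height} and $\sB\le\sqrt{\sB\sG}$. It follows that $I(t_1)-I(t_0)$ obeys the same bound. Splitting the last integral at $t_0$, we get from~\eqref{eq:relen}
\begin{equation}\label{eq:split}
\int_0^{t_1}\sqrt{\sB\sG}\lesssim I(t_0)+\sqrt\tau\,I(t_1).
\end{equation}
Choose $S_0$ and then $\tau$ small. The terms in $I(t_1)$ are absorbed, which leaves $I(t_1)\lesssim I(t_0)$. Since $I(0)=\delta$, at most $1+T/\tau$ steps prove the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:verigin}]
Whenever~\eqref{eq:close} holds, Propositions~\ref{prop:relen} and~\ref{prop:closed} give
\begin{equation}\label{eq:final}
\esssup_{(0,T')}(\sB+\sZ^2)+\int_0^{T'}(\sG+\sD)\lesssim\delta .
\end{equation}
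Here we used $\sZ^2\lesssim\sQ$, which follows from $\sZ\lesssim l+\sQ/l$ for all $l>0$. The integrands in~\eqref{eq:main1} and~\eqref{eq:main2} are $O(\sG+\sD)$ after integration in space. It remains to verify~\eqref{eq:close} with $T'=T$.

In case (b), $\sZ$ is continuous and $\sZ(0)\lesssim\delta_1$. As long as $\sZ\le\delta_0$, estimate~\eqref{eq:final} gives $\sZ\lesssim\sqrt{\delta_1}$. For small $\delta_1$, the value $\delta_0$ is therefore never reached.

In case (a), we claim that for some $\delta_2>0$ the conditions
\[
\eps\le\delta_2,\qquad\cE(t)\le\bar\cE(t)+\delta_2,\qquad\|g(t)\|_*\le\delta_2
\]
imply $\sZ(t)\le\delta_0$. Suppose that this fails along a sequence with $\delta_2\to0$ and $t_n\to t$. After passing to a subsequence, $\rho_n\rightharpoonup\bar\rho(t)$ in $L^m$. By $BV$ compactness and~\eqref{eq:layer}, $\chi_n$ and $\varphi_n$ converge in $L^2$ to a characteristic function $\chi\ne\bar\chi(t)$. Since $\sigma|\nabla\chi_n|\le\A_n$, lower semicontinuity gives $\cE_{\rm sh}(\bar\rho(t),\chi)\le\bar\cE(t)$. This contradicts (a).

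Now consider the continuous function
\[
K(t):=\sN(t)+\Big(\cE_0-\int_0^t\!\!\int_\Omega\rho|\bu|^2-\bar\cE(t)\Big)_+,\qquad K(0)\le\delta .
\]
As long as $K\le\delta_2$, the claim and iv) give~\eqref{eq:close}. We also have
\[
\Big|\int_\Omega\rho|\bu|^2-\bar\rho|\bar\bu|^2\Big|\lesssim\sD+\sqrt\sD+\sqrt\sG ,
\]
so~\eqref{eq:final} gives $K\lesssim\sqrt\delta$. For small $\delta_1$, the value $\delta_2$ is never reached.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In~\cite{KM}, the initial phase field minimizes the energy at density $\rho_0$. Comparison with the optimal profile in the variable $s/\eps$ gives $\cE_0\le\bar\cE(0)+C\eps$. Hence $\delta\lesssim\eps^\alpha$.

The weak formulation in~\cite{KM} allows a measure in place of $\rho^m$, so we check that the scheme produces no defect. For fixed $\eps$, its discrete solutions satisfy $\nabla\rho_n^m=\rho_n(\nabla\varphi_n-\bu_n)$. The discrete energy inequality thus bounds $\rho_n^m$ in $L^\infty_tL^1_x\cap L^1_tW^{1,1}_x$, and hence in $L^{1+1/d}$. The discrete densities converge a.e.\ along a subsequence, so the limit of $\rho_n^m$ is $\rho^m$. Theorem~\ref{thm:verigin} now applies.
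\end{proof}

\section{The Cahn--Hilliard equation and the Mullins--Sekerka problem}\label{sec:MS}

Let $U$, $\Gamma$, $\bar\chi$ and $\bar\mu$ have the regularity required in Definition~\ref{def:classical}, with no sign condition on $\bar\mu$. They form a classical Mullins--Sekerka flow if $\partial_t\bar\chi=\Delta\bar\mu$ in the sense of distributions, with Neumann boundary condition, and $\bar\mu=\sigma H$ on $\Gamma$.

\begin{definition}[Weak solution]\label{def:MS}
Let $\eps\ge0$. A pair $(\varphi,\mu)$ with $\mu\in L^2(0,T;H^1(\Omega))$ is a weak solution with data $(\varphi_0,\cE_0)$ if the following hold.
\begin{itemize}
\item[i)] $\partial_t\varphi=\Delta\mu$ weakly, with Neumann boundary condition and $\varphi(0)=\varphi_0$.
\item[ii)] $\int\nabla Y:\mathrm d\T=\int_\Omega\varphi\div(\mu Y)\dd x$ for a.e.\ $t$ and all $Y\in C^1_c(\Omega;\R^d)$.
\item[iii)] $\A(\overline\Omega)+\int_0^t\int_\Omega|\nabla\mu|^2\le\cE_0$ for a.e.\ $t$.
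\end{itemize}
\end{definition}

Solutions of the Cahn--Hilliard equation, for which $\mu=-\eps\Delta\varphi+F'(\varphi)/\eps$, are of this kind, because $\div\T=\mu\nabla\varphi$. For $\eps=0$ the definition includes the $BV$ solutions of~\cite{LS} that satisfy the energy inequality.

\begin{theorem}\label{thm:MS}
Let $d\ge2$ and $\alpha\in(0,1)$, and let a classical Mullins--Sekerka flow on $[0,T]$ be given. There are $\delta_1>0$ and $C$ such that every weak solution, for any $\eps\ge0$, with
\[
\delta:=\big(\cE_0-\sigma\Hd(\Gamma(0))\big)_++\|\varphi_0-\bar\chi(0)\|_*+\eps^\alpha\le\delta_1
\]
satisfies
\[
\int_0^T\|\varphi-\bar\chi\|_{L^1}+\big|\A(\overline\Omega)-\sigma\Hd(\Gamma)\big|+\|\mu-\bar\mu\|_{H^1}^2\dd t\le C\delta .
\]
\end{theorem}

\begin{remark}
For $\eps=0$ and $\delta=0$ this is weak--strong uniqueness. For Cahn--Hilliard solutions, $\delta\to0$ as soon as the initial data converge to $\bar\chi(0)$ in $L^1$ and their energies converge to $\sigma\Hd(\Gamma(0))$. For the optimal profile in the variable $s/\eps$ we have $\delta\lesssim\eps^\alpha$.
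\end{remark}

We keep the notation of Section~\ref{sec:verigin}, with
\[
g:=\varphi-\bar\chi,\qquad w:=\mu-\bar\mu,\qquad\mathsf f:=0,\qquad c:=0,\qquad\kappa:=1 .
\]
We put $\sD:=\|\nabla w\|_{L^2}^2$ and $\sN(t):=\|g(0)\|_*+\int_0^t\|\nabla w\|_{L^1}$. Lemmas~\ref{lem:excess} and~\ref{lem:coerc} hold with the same proofs. Now $g=\zeta+e_0$ with $e_0=\varphi-\chi$, and~\eqref{eq:dweight} gives
\begin{equation}\label{eq:e0MS}
\int_\Omega|s|^{-\beta}|e_0|\lesssim\int_\Omega\sq+|s|^{-2\beta}\mathsf d\lesssim\sB .
\end{equation}
As before, we first assume~\eqref{eq:close}, with $\delta_0$ small.

\subsection{Relative energy inequality}
By ii), for $Y=\eta X\nabla s$,
\[
\int\nabla Y:\mathrm d(\T-\bar\T)=\int_\Gamma wX\dd\Hd+\int_\Omega g\div(\mu Y)\dd x .
\]
The last term is $O(\|X\|_{C^1}(\sG+\|g\|_{L^2}\|w\|_{H^1}))$, and $\|g\|_{L^2}^2\lesssim\sZ+\eps$ is small. Taking $X=1$ in~\eqref{eq:stress} and using Poincar\'e's inequality, we get
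\begin{equation}\label{eq:wMS}
\|w\|_{H^1}\lesssim\sqrt\sD+\sG .
\end{equation}
Hence Lemma~\ref{lem:YL} holds. Now let $\mathcal R:=\A(\overline\Omega)-\sigma\Hd(\Gamma)-\int\bar\mu g$. Then
\[
\mathcal R=\sE+\int\zeta(\sigma\div\xi-\bar\mu)-\int\bar\mu e_0 ,
\]
which gives~\eqref{eq:lower}. From i) and iii),
\[
\mathcal R(t)+\int_0^t\sD\le C\delta+\int_0^t\Big(\int_\Gamma w[\![\partial_s\bar\mu]\!]-\int_\Omega g\,\partial_t\bar\mu\Big)\le C\delta+C\int_0^t\sH .
\]
Thus Proposition~\ref{prop:relen} holds as well.

\subsection{The dual problem}
We use the setting of Section~\ref{sec:dual}, with $c_\pm=0$ and $\bar\rho_\pm=\kappa_0=1$. Thus
\[
\omega=\sqrt P,\qquad L=\Lambda+2\sigma P^{3/2},\qquad|L|\simeq|\Lambda|+\kk^3 .
\]
Define $\psi^0$ and $X$ by~\eqref{eq:psi0}, and put $R:=\Delta\psi^0$ off $\Gamma$. The leading symbol of $R$ cancels as before. The symbols of $\psi^0$, $\nabla\psi^0$, $X$, $\nabla X$ and $R$ lie in $\cS(\kk^2/|L|)\subset\cS(a^{-1/3})$. These functions are therefore $O(\tau^\gamma)$.

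Time derivatives need a different argument. For a weight $M=M(k)$, let $\cS'(M)$ consist of the sums of a symbol in $\cS(M)$ that is independent of $\Lambda$ and a symbol in $\cS(M\kk^3/|L|)$. We have $\sum_j8^i/(4^j+8^i)\lesssim1+i$, so Lemma~\ref{lem:op} gives
\[
|\Op(\fm)\phi|\lesssim\sum_{i\ge0}(1+i)M_i\qquad\text{for }\fm\in\cS'(M).
\]
Note that $\Lambda/L=1-2\sigma P^{3/2}/L$. Hence the symbols of $\partial_t\psi^0$ and $\partial_tR$, at fixed $(y,s)$, and the symbol $1-\fk=(1-e^{-\omega|s|})\Lambda/L$ lie in $\cS'$, with the respective weights
\[
e^{-c_0\kk|s|},\qquad\kk e^{-c_0\kk|s|},\qquad1\wedge\kk|s| .
\]
With~\eqref{eq:extract} we conclude that
\begin{equation}\label{eq:MSbounds}
|\partial_t\psi^0|\lesssim|s|^{-\beta},\qquad\partial_tR=\partial_jR^j+R^0,\qquad|R^j|+|R^0|\lesssim|s|^{-\beta},
\end{equation}
and that $\vartheta\eta J_0\Op(1-\fk)\phi$ is tangential.

Let $\varkappa(t):=\int_\Omega R\dd x/\Hd(\Gamma(t))$, and let $\psi^1$ be the mean-free solution of the Neumann problem
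\[
-\Delta\psi^1=R-\varkappa\,\Hd\llcorner\Gamma(t).
\]
Then $|\varkappa|+\|\psi^1\|_{W^{1,\infty}}\lesssim\tau^\gamma$. The function $\psi:=\psi^0+\psi^1$ vanishes near $t_1$, is harmonic off $\Gamma$, and has flux jump $X+\varkappa$.

Pull the equation for $\psi^1$ back by $\Theta_t$ and differentiate in time. By~\eqref{eq:MSbounds} and $2d\beta<1$, we have $|\varkappa'|\lesssim1$, and the differentiated source is bounded in the dual of $W^{1,(2d)'}(\Omega)$. The $L^p$ estimate for the Neumann problem gives
\[
\partial_t\psi^1=v+O(\tau^\gamma),\qquad\|v(t)\|_{C^{1/2}(\overline\Omega)}\lesssim\|v(t)\|_{W^{1,2d}(\Omega)}\lesssim1 .
\]

We now repeat Step 3 of the proof of Proposition~\ref{prop:dual}, applying Lemma~\ref{lem:YL} to $X+\varkappa$. Three terms change. The term containing $e_0$ is $O(\sB)$ by~\eqref{eq:e0MS}. Replacing $J$ by $J_0$ in $\int\zeta\,\partial_t\psi^0$ costs $C\int|s|^{1-\beta}|\zeta|\lesssim\sqrt{\sB\sG}$. Finally, there is the new term $\int\zeta v$. Using~\eqref{eq:tang} to replace $\fk$ by $1$, we arrive at
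\begin{equation}\label{eq:MSdual}
\Big|\int_{t_0}^{t_1}\!\!\int_\Gamma h\phi\Big|\lesssim\tau^\gamma I(t_1)+\int_0^{t_1}\sqrt{\sB\sG}+\int_0^{t_1}\Big|\int_\Omega\zeta v\Big|\dd t .
\end{equation}

\subsection{Control of the phase error}

\begin{proof}[Proof of Theorem~\ref{thm:MS}]
We first estimate the last term in~\eqref{eq:MSdual}. Fix $t$ and $l>0$. Choose $\tilde v$ with $\|v(t)-\tilde v\|_\infty\le l$ and $\|\tilde v\|_{C^5}\le C_l$. For $t'\le t$, let $\tilde\psi(t')$ be harmonic off $\Gamma(t')$, with Neumann condition on $\partial\Omega$ and with values $\tilde v\circ\Theta_t\circ\Theta_{t'}^{-1}$ on $\Gamma(t')$. By elliptic regularity, its Lipschitz norm in space and time and the $C^2$ norm of its flux jump are at most $C_l$. Testing i) with $\tilde\psi$ and using Lemma~\ref{lem:YL}, we find
\[
\Big|\int_\Omega g(t)\tilde\psi(t)\Big|\le C_l\Big(\delta+\int_0^t\sH\Big)\le C_lI(t).
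\]
Moreover, $|\tilde v-\tilde\psi(t)|\le C_l|s|$ and $\|g-\zeta\|_{L^1}+\sQ\lesssim\sB\lesssim I(t)$. Hence
\[
\Big|\int_\Omega\zeta v\Big|\le l\sZ+C_lI(t).
\]
We use this on $(t_0,t_1)$, and the trivial bound $C\sZ$ on $(0,t_0)$. Together with~\eqref{eq:height} and~\eqref{eq:split}, estimate~\eqref{eq:MSdual} gives
\[
I(t_1)\le CI(t_0)+\big(C\tau^\gamma+Cl+C_l\tau\big)I(t_1).
\]
Choosing $l$ and then $\tau$ small and iterating, we obtain~\eqref{eq:final}.

It remains to verify~\eqref{eq:close}. Since $\zeta$ is bounded in $BV$, Ehrling's lemma and~\eqref{eq:layer} give $\sZ\le l+C_l(\sN+\sqrt\eps)$ for every $l>0$. So there is $\delta_2>0$ such that $\sN\le\delta_2$ implies $\sZ\le\delta_0$ for small $\eps$. The function $\sN$ is continuous, and~\eqref{eq:final} gives $\sN\lesssim\sqrt\delta$ as long as $\sN\le\delta_2$. For small $\delta_1$, condition~\eqref{eq:close} therefore holds with $T'=T$. The theorem follows from~\eqref{eq:final} and~\eqref{eq:wMS}.
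\end{proof}

\appendix
\section{Fourier--Laplace operators}\label{app}

Let $\kk:=(1+|k|^2)^{1/2}$, and let $M(k,\Lambda)>0$ be a weight on $\R^{d-1}\times(1+i\R)$. We write $\fm\in\cS(M)$ if, for all multi-indices $\nu,\nu'$ and all $n\ge0$,
\[
|\partial_{y,t}^{\nu}\partial_k^{\nu'}\partial_\Lambda^n\fm(y,t,k,\Lambda)|\le C_{\nu,\nu',n}\,M\,\kk^{-|\nu'|}|\Lambda|^{-n}.
\]
Here $y$ ranges over a compact subset of the chart and $t\in[0,T]$. Symbols and weights may depend on $s$ as a parameter, and the constants are then uniform in $s$. For $\phi$ as in Section~\ref{sec:dual}, put
\begin{align*}
\hat\phi(k,\Lambda)&:=\iint e^{-ik\cdot y+\Lambda t}\phi\dd y\dd t,\\
\Op(\fm)\phi(y,t)&:=(2\pi)^{-d}\iint_{\operatorname{Re}\Lambda=1}e^{ik\cdot y-\Lambda t}\,\fm\,\hat\phi\dd k\dd\operatorname{Im}\Lambda .
\end{align*}
Then $\Op(1)\phi=\phi$, and
\[
\partial_j\Op(\fm)=\Op(ik_j\fm+\partial_j\fm),\qquad\partial_t\Op(\fm)=\Op(-\Lambda\fm+\partial_t\fm).
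\]
All symbols in this paper are holomorphic and polynomially bounded for $\operatorname{Re}\Lambda\ge1$. Shifting the contour to the right shows that $\Op(\fm)\phi$ vanishes at times later than the support of $\phi$.

Take a smooth partition of unity subordinate to the blocks $\kk\simeq2^i$, $|\Lambda|\simeq4^j$, with $i,j\ge0$. Let $M_{ij}$ be the supremum of $M$ on the block $(i,j)$. If $M=M(k)$, we write $M_i$.

\begin{lemma}\label{lem:op}
Let $\fm\in\cS(M)$ and $t,t+u\in[0,T]$ with $u>0$. Then
\begin{align}
|\Op(\fm)\phi|&\lesssim\sum_{i,j}M_{ij}(1\wedge4^j\tau),\label{eq:block}\\
|\Op(\fm)\phi(t+u)-\Op(\fm)\phi(t)|&\lesssim\sum_{i,j}M_{ij}(1\wedge4^ju).\label{eq:incr}
\end{align}
If $\fm$ and $M$ are independent of $\Lambda$, then $|\Op(\fm)\phi|\lesssim\sum_iM_i$. Moreover,
\begin{equation}\label{eq:gain}
|\Op(\fm)\phi|\lesssim\tau^{\beta/4}\qquad\text{if }\fm\in\cS(a^{-\beta}),
\end{equation}
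and every $\fm\in\cS(M)$ admits a decomposition
\begin{equation}\label{eq:extract}
\Op(\fm)=\partial_j\Op(\fm^j)+\Op(\fm^0),\qquad\fm^j,\fm^0\in\cS(M/\kk).
\end{equation}
The same decomposition holds within the classes $\cS'$.
\end{lemma}

\begin{proof}
Let $\fm_{ij}$ be the piece of $\fm$ on the block $(i,j)$. Integration by parts in $k$ and $\operatorname{Im}\Lambda$ shows that the kernel of $\Op(\fm_{ij})$ is bounded by
\[
CM_{ij}\,e^{t'-t}\,\frac{2^{i(d-1)}}{(1+2^i|y-y'|)^{d}}\,\frac{4^j}{(1+4^j|t-t'|)^2}.
\]
Since $|\phi|\le1$ and $\phi$ is supported in a time interval of length $\tau$, this gives~\eqref{eq:block}. The same kernel bound gives $|\partial_t\Op(\fm_{ij})\phi|\lesssim4^jM_{ij}$, and hence~\eqref{eq:incr}. If $\fm$ is independent of $\Lambda$, the operator acts at fixed $t$, and we decompose in $k$ only.

Estimate~\eqref{eq:gain} follows from~\eqref{eq:block}, because
\[
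(2^i+2^j)^{-\beta}(1\wedge4^j\tau)\le2^{-(i+j)\beta/4}\tau^{\beta/4}.
\]
For~\eqref{eq:extract}, take $\fm^j:=-i\,\mathsf g^{nj}k_n\fm/P$ and $\fm^0:=\fm/P-\partial_j\fm^j$. These operations preserve independence of $\Lambda$, which gives the statement for $\cS'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Luckhaus} S.~Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature, \emph{European J. Appl. Math.} 1 (1990), 101--111.
\end{thebibliography}

\end{document}
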